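# Quasi-polynomial hitting sets for all multilinear depth-3 and depth-4 circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agrawal, Gurjar, Korwar and Saxena gave a hitting set of size $n^{O(\delta\log k)}$ for $n$-variate multilinear depth-3 circuits of top fan-in $k$ and distance $\delta$. The distance of a general multilinear depth-3 circuit can be linear in $n$. We remove the dependence on distance. Over every field, we construct a hitting set of size $n^{O(\log k\cdot\log\log(nk))}$ for all multilinear depth-3 circuits. We also prove their conjecture that such circuits have low-support rank concentration after an efficient (quasi-polynomial degree) shift. The method gives quasi-polynomial hitting sets for multilinear depth-4 circuits, and for depth-3 circuits whose product gates have polylogarithmic individual degree. The best previous bounds for these three classes were subexponential.

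## 1. Introduction

A *multilinear depth-3 circuit* of top fan-in $k$ over a field $\mathbb F$ computes

$$f=\sum_{i=1}^k\prod_j g_{ij}\in\mathbb F[x_1,\dots,x_n],\tag{1}$$

where the $g_{ij}$ are affine forms and the factors of each product use pairwise disjoint sets of variables. Different products may partition the variables in unrelated ways. In a *multilinear depth-4 circuit*, the $g_{ij}$ are instead sparse multilinear polynomials.

A *hitting set* for a class of polynomials is a set of points such that every nonzero member of the class is nonzero at one of them. It is *explicit* if it can be listed deterministically in time polynomial in the stated size bound. An explicit hitting set gives a deterministic black-box identity test.

As usual, a finite field that is too small is replaced by an extension whose degree is logarithmic in the size bound. In characteristic zero our points have integer coordinates. Throughout, $n,k\ge2$ and $\log$ has base 2.

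### 1.1 Previous results

**Bounded distance.** The main theorem of Agrawal, Gurjar, Korwar and Saxena [AGKS13] gives a hitting set of size $n^{O(\delta\log k)}$ when the $k$ partitions in (1) have *distance* $\delta$. This parameter measures how far the partitions are from a chain of refinements, and it can be $\Theta(n)$. The theorem extends the set-multilinear case, where all partitions coincide [ASS13]. The journal version [AGKS15] obtains $(nk)^{O(\delta\log n)}$ through read-once oblivious algebraic branching programs (ROABPs).

**Other subclasses.** Polynomial-size hitting sets are known for constant top fan-in, at depth 3 [SS12] and at multilinear depth 4 [SV11]. Quasi-polynomial hitting sets are known for sums of constantly many ROABPs, and hence for circuits with constantly many distinct partitions [GKST15].

Recently, polynomial-size hitting sets were found in characteristic zero for polynomials with a low-dimensional space of partial derivatives [B+26]. This does not cover (1), since that space has dimension $2^n$ already for $x_1\cdots x_n$.

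**The full classes.** To our knowledge, the best previous bounds are the following.

- For multilinear formulas of size $2^{n^\beta}$, Oliveira, Shpilka and Volk [OSV15] give hitting sets of size $2^{\tilde O(n^{2/3+2\beta/3})}$ at depth 3 and $2^{\tilde O(n^{2/3+4\beta/3})}$ at depth 4.
- In characteristic zero, the lower bounds of Limaye, Srinivasan and Tavenas [LST21], combined with [CKS19], give size $2^{O(n^\varepsilon)}$ for all polynomial-size constant-depth circuits, for every fixed $\varepsilon>0$. Andrews and Forbes [AF22] give another subexponential construction.

We know of no earlier quasi-polynomial test for multilinear depth-3 circuits, even in the white-box setting.

### 1.2 New results

All results hold over every field.

**Theorem 1.** Multilinear depth-3 circuits in $n$ variables with top fan-in at most $k$ have an explicit hitting set of size
$$n^{O(\log k\cdot\log\log(nk))}.$$

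Thus the factor $\delta$ in [AGKS13] is replaced by $\log\log(nk)$, with no hypothesis on the partitions. For polynomial-size circuits the bound is $n^{O(\log n\log\log n)}$.

For $k=2^{n^\beta}$ with $0<\beta<1$, the bound is $2^{\tilde O(n^\beta)}$. This is optimal up to the logarithmic factors in the exponent, because some nonzero combination of $k$ fixed multilinear monomials vanishes on any $k-1$ given points.

**Theorem 2 (rank concentration).** There are explicit positive integers $w_1,\dots,w_n\le n^{O(\log k\cdot\log\log(nk))}$ with the following property. Let $D=(P_1,\dots,P_k)\in\mathbb F^k[x]$ be the vector of product gates of any multilinear depth-3 circuit. Then every coefficient vector of
$$D(x_1+t^{w_1},\dots,x_n+t^{w_n})$$
lies in the $\mathbb F(t)$-span of the coefficient vectors of its monomials of degree less than $100\ln k+2$.

This proves the concentration conjecture for multilinear depth-3 circuits in [AGKS13, Sections 2 and 6]. Our shift has quasi-polynomial degree, as do the depth-3 shifts in that paper.

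**Theorem 3 (depth 4).** Let $N\ge\max(n,k,4)$. Multilinear depth-4 circuits (1) in which the $g_{ij}$ have at most $N$ monomials in total have an explicit hitting set of size
$$2^{O(\log^2N\cdot\log^2n\cdot\log k\cdot\log\log N)}\le N^{O(\log^4N\log\log N)}.$$

**Theorem 4 (beyond multilinearity).** Consider sums of $k$ products of polynomials of degree at most $d$, where each variable occurs in at most $r$ factors of each product. This class has an explicit hitting set of size
$$(nrd)^{O(r^2d^2\log k\log n)}.$$

The case $d=1$ of Theorem 4 is the class of multi-$r$-ic depth-3 circuits of [KS15].

### 1.3 The idea, and credit for its ingredients

Suppose $f$ vanishes to high order at $\gamma=(t^{w_1},\dots,t^{w_n})$. After taking a coefficient and substituting $x_j=\gamma_j$ outside a small set $S$, we obtain a circuit for
$$\alpha(t)\prod_{a\in S}(x_a-t^{w_a}).$$
By multilinearity, only $|S|$ factors of each product gate still contain variables. The other factors have become scalars in $\mathbb F(t)$.

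We have no control over these scalars or over $\alpha$. We therefore count dimensions over a subfield $\mathbb F(t^W)$, since multiplying a subspace by a nonzero scalar does not change its dimension. We choose the weights so that a suitable subspace grows substantially when multiplied by the $t^{w_a}$ with $a\in S$, but grows very little when multiplied by the other $t^{w_j}$. This forces $k\ge 2^{\Omega(|S|)}$.

Several ingredients have precedents:

- Shifting to obtain concentration is due to [ASS13].
- Reducing identity testing to a lower bound for multiples of a shifted monomial is the "hardness of representation" approach of [SV15]. See [FSTW16] for other lower bounds for multiples.
- Multiplying by a space of monomials and counting dimensions is in the spirit of shifted partial derivatives [Kay12], which were used for identity testing in [For15].
- Generators built from set systems come from [NW94, KI04]. The closure argument in Lemma 6 is familiar from proof complexity [ABRW04].
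- Hashing variables and taking coefficients, as in Section 6, appears in [OSV15].

The proofs are self-contained apart from textbook facts.

## 2. Products of factors of small diameter

For $T\subseteq[n]$, write $x_T=\prod_{j\in T}x_j$, and let $\mathbf 1_T$ be the indicator vector of $T$.

The *diameter* of a multilinear polynomial is the largest value of $|C\triangle C'|$ over pairs of monomials $x_C,x_{C'}$ occurring in it. Constants have diameter 0. A *$d$-product* is a product of multilinear polynomials over $\mathbb F$, each of diameter at most $d$, on pairwise disjoint sets of variables. Affine forms have diameter at most 2, so a multilinear depth-3 circuit is a sum of $k$ 2-products.

For $T\subseteq B\subseteq[n]$, let $[x_T]_Bf$ denote the coefficient of $x_T$ when $f$ is viewed as a polynomial in the variables indexed by $B$.

**Lemma 5.** Let $P=\prod_jg_j$, where the $g_j$ are multilinear on disjoint variable sets $V_j$. Then $[x_T]_BP$ is either zero or equal to $\prod_j[x_{T\cap V_j}]_B\,g_j$. In particular, if $P$ is a $d$-product, then so is $[x_T]_BP$.

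*Proof.* The coefficient is zero if $T\not\subseteq\bigcup_jV_j$. Otherwise the formula follows from disjointness.

The monomials of $[x_{T\cap V_j}]_B\,g_j$ are the $x_{C\setminus B}$ for which $x_C$ occurs in $g_j$ and $C\cap B=T\cap V_j$. For two such sets, $(C\setminus B)\triangle(C'\setminus B)=C\triangle C'$. So the diameter does not increase. ∎

## 3. A set system

**Lemma 6.** Let $s\ge1$ and $E\ge4$ be integers, and put
$$h=4E\lceil\log(4n)\rceil,\qquad m=128\,Esh.$$
In deterministic time $n^{O(s)}\operatorname{poly}(m)$ one can construct sets $I_1,\dots,I_n\subseteq[m]$ with the following property. For every $M\subseteq[n]$ with $|M|\ge2s$, there are a set $S\subseteq M$ of size $s$ and pairwise disjoint sets $B_a\subseteq I_a$ $(a\in S)$, each of size $h$, such that

1. $B_a\cap I_{a'}=\varnothing$ for distinct $a,a'\in S$;
2. $\sum_{a\in S}|B_a\cap I_j|\le h/E$ for every $j\in[n]\setminus S$.

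*Proof.* Put $\varepsilon=1/(4E)$, $q=2h$ and $b=64Es$. Identify $[m]$ with $[q]\times[b]$, and write $\Gamma(J)=\bigcup_{j\in J}I_j$.

*Step 1: an expander.* We construct sets $I_j$ of size $q$ satisfying
$$|\Gamma(J)|\ge(1-\varepsilon)q|J|\qquad\text{whenever }|J|\le4s.\tag{2}$$

We fill in a table $\varphi:[n]\times[q]\to[b]$ one entry at a time, and set $I_j=\{(c,\varphi(j,c)):c\in[q]\}$. For a partly filled table and $J\subseteq[n]$, let $X_J$ be the number of filled entries in the rows $J$, minus the number of distinct points of $[q]\times[b]$ they define. Let $Y_J$ be the number of unfilled entries in those rows. Consider
$$\Psi=\sum_{1\le|J|\le4s}2^{X_J-\varepsilon q|J|}\,(1+\varepsilon/4)^{Y_J}.$$

We have $1+\varepsilon/4\le2^{\varepsilon/2}$ and $\varepsilon q/2=\lceil\log(4n)\rceil$. Hence initially
$$\Psi\le\sum_{i\ge1}\bigl(n2^{-\varepsilon q/2}\bigr)^i\le\tfrac13.$$

Suppose an entry in row $j$ is filled uniformly at random. For each $J\ni j$, the number $Y_J$ drops by one. The number $X_J$ increases by one with probability at most $4s/b=\varepsilon/4$, and is otherwise unchanged. So $\Psi$ does not increase in expectation, and by trying all $b$ values we find one that does not increase it.

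When the table is full, every summand of $\Psi$ is less than 1. Thus $q|J|-|\Gamma(J)|=X_J<\varepsilon q|J|$ for $1\le|J|\le4s$, which gives (2). The running time is as claimed.

*Step 2: closure.* Fix $M_0\subseteq M$ of size $2s$, and start with $J=M_0$. While some $j\notin J$ has $|I_j\cap\Gamma(J)|>2\varepsilon q$, add it to $J$. After $2s$ additions we would have $|J|=4s$ and
$$|\Gamma(J)|<2sq+2s(1-2\varepsilon)q=(1-\varepsilon)\,4sq,$$
contradicting (2). So the process stops with $|J|<4s$ and
$$|I_j\cap\Gamma(J)|\le2\varepsilon q=h/E\qquad\text{for all }j\notin J.\tag{3}$$

*Step 3: private points.* Call a point *shared* if it belongs to at least two of the sets $I_j$ with $j\in J$. A point belonging to $c\ge2$ of them contributes $c-1\ge c/2$ to $q|J|-|\Gamma(J)|$. By (2), the number of pairs $(j,\ell)$ with $j\in J$ and $\ell\in I_j$ shared is therefore at most
$$2\varepsilon q|J|\le16\varepsilon hs\le hs.$$
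So at most $s$ members $a$ of $M_0$ have more than $h$ shared points in $I_a$. Let $S$ consist of $s$ of the other members of $M_0$. For $a\in S$, let $B_a$ consist of $h$ unshared points of $I_a$, which exist because $|I_a|=2h$.

Each $B_a$ is disjoint from every $I_j$ with $j\in J\setminus\{a\}$. This gives the disjointness of the $B_a$, property 1, and property 2 for $j\in J\setminus S$. For $j\notin J$, property 2 follows from (3). ∎

## 4. The weights

Fix integers $s,d\ge1$, and apply Lemma 6 with $E=160d$. Then $m=O(d^2s\log n)$.

Let $p_1,\dots,p_m$ be the first $m$ primes greater than $3h$, and put $W=p_1\cdots p_m$. Since $3h\le m$, these are among the first $2m$ primes. Chebyshev's bound gives $p_\ell=O(m\log m)$, so
$$W=2^{O(m\log m)}.\tag{4}$$

Using the Chinese remainder theorem, define $w_j\in\{1,\dots,W\}$ by
$$w_j\equiv\begin{cases}1\pmod{p_\ell}&\text{if }\ell\in I_j,\\0\pmod{p_\ell}&\text{if }\ell\notin I_j.\end{cases}$$
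Write $w(T)=\sum_{j\in T}w_j$ and $\mathbb Z_W=\mathbb Z/W\mathbb Z$. For $S\subseteq[n]$, let
$$\Lambda_S=\Bigl\{\sum_{j\notin S}\nu_jw_j\bmod W\ :\ \nu_j\in\mathbb Z,\ \sum_{j\notin S}|\nu_j|\le ds\Bigr\}.$$

**Lemma 7.** For every $M\subseteq[n]$ with $|M|\ge2s$, there are $S\subseteq M$ of size $s$ and $U\subseteq\mathbb Z_W$ such that

(a) $U+\{w(T):T\subseteq S\}=\mathbb Z_W$;

(b) $|U+\Lambda_S|\le e^{-s/50}\,W$.

*Proof.* Take $S$ and the sets $B_a$ from Lemma 6. Put $\rho_\ell=\lceil p_\ell/(3h)\rceil$. Since $p_\ell>3h$,
$$\frac1{3h}\le\frac{\rho_\ell}{p_\ell}\le\frac2{3h}.$$
For $a\in S$, define a homomorphism $\theta_a:\mathbb Z_W\to\mathbb R/\mathbb Z$ by
$$\theta_a(y)=\sum_{\ell\in B_a}\frac{\rho_\ell\,y}{p_\ell}\bmod1.$$
Let $\|\cdot\|$ denote distance to the nearest integer. We have $\theta_a(w_j)=\sum_{\ell\in B_a\cap I_j}\rho_\ell/p_\ell$. Lemma 6 therefore gives
$$\theta_a(w_a)\in[\tfrac13,\tfrac23],\qquad\theta_a(w_{a'})=0\quad\text{for }a'\in S\setminus\{a\},\tag{5}$$
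and
$$\sum_{a\in S}\|\theta_a(w_j)\|\le\frac hE\cdot\frac2{3h}=\frac1{240d}\qquad\text{for }j\notin S.\tag{6}$$

Let $U$ be the Bohr set
$$U=\{y\in\mathbb Z_W:\ \|\theta_a(y)\|\le\tfrac13\text{ for all }a\in S\}.$$

(a) Given $y\in\mathbb Z_W$, let $T=\{a\in S:\|\theta_a(y)\|>1/3\}$. For $a\in S\setminus T$, (5) gives $\theta_a(y-w(T))=\theta_a(y)$, which has norm at most $1/3$. For $a\in T$, it gives $\theta_a(y-w(T))=\theta_a(y)-\theta_a(w_a)$. Both terms lie in $[1/3,2/3]$, so their difference has norm at most $1/3$. Hence $y-w(T)\in U$.

(b) Call $a\in S$ *far* for $y$ if $\|\theta_a(y)\|\ge3/8$. Suppose $y=u+\lambda$ with $u\in U$ and $\lambda\in\Lambda_S$. Every far index satisfies $\|\theta_a(\lambda)\|\ge3/8-1/3=1/24$. By (6), $\sum_a\|\theta_a(\lambda)\|\le s/240$. So every element of $U+\Lambda_S$ has at most $s/10$ far indices.

Now let $y$ be uniform in $\mathbb Z_W$. Its residues modulo the $p_\ell$ are independent and the $B_a$ are disjoint, so the $\theta_a(y)$ are independent. Each $\theta_a(y)$ is uniform on the image of $\theta_a$, which consists of some number $N_a$ of equally spaced points of the circle. For $\ell\in B_a$, the image contains $\rho_\ell/p_\ell$, an element of order $p_\ell$. Thus $N_a\ge20$.

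The arc $[3/8,5/8]$ contains at least $N_a/4-1\ge N_a/5$ of these points. So each index is far with probability at least $1/5$. By Hoeffding's inequality, the probability that at most $s/10$ indices are far is at most $\exp(-2s/10^2)=e^{-s/50}$. ∎

## 5. Concentration and the depth-3 hitting set

Let $s=\lfloor50\ln k\rfloor+1$, so that $ke^{-s/50}<1$. Take the weights of Section 4 for the parameters $s,d$. Put $K=\mathbb F(t)$ and $\gamma=(t^{w_1},\dots,t^{w_n})$.

**Proposition 8.** Let $P_1,\dots,P_k\in\mathbb F[x]$ be $d$-products, and let $c_1,\dots,c_k\in K$. If $f=\sum_ic_iP_i$ is nonzero, then $f(x+\gamma)\in K[x]$ contains a monomial of degree less than $2s$.

*Proof.* Let $x_M$ be a monomial of least degree in $f(x+\gamma)$, and let $\alpha\ne0$ be its coefficient. Suppose $|M|\ge2s$. Take $S$ and $U$ from Lemma 7, and write $\Lambda=\Lambda_S$.

In every characteristic, $K$ has the basis $1,t,\dots,t^{W-1}$ over the subfield $K_0=\mathbb F(t^W)$. For $A\subseteq\mathbb Z_W$, let $K_A$ be the $K_0$-span of the powers $t^\nu$ with $\nu\in\mathbb Z$ and $\nu\bmod W\in A$. Then
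$$\dim_{K_0}K_A=|A|,\qquad K_AK_{A'}\subseteq K_{A+A'}.$$

*Step 1: restrict to $S$.* No proper subset of $M$ supports a monomial of $f(x+\gamma)$. Setting $x_j=0$ for all $j\notin M$ in $f(x+\gamma)$ therefore leaves exactly $\alpha x_M$. Equivalently,
$$f\big|_{x_j=\gamma_j\ (j\notin M)}=\alpha\prod_{a\in M}(x_a-t^{w_a}).$$
Apply $[x_{M\setminus S}]_{M\setminus S}$ to both sides. This gives
$$\alpha\prod_{a\in S}(x_a-t^{w_a})=\sum_{i=1}^kc_i\,P_i'\big|_{x_j=\gamma_j\ (j\notin M)},\tag{7}$$
where $P_i'=[x_{M\setminus S}]_{M\setminus S}P_i$. By Lemma 5, $P_i'$ is a $d$-product. It contains no variable indexed by $M\setminus S$.

*Step 2: normalize each product.* A factor of $P_i'$ with no variable indexed by $S$ becomes an element of $K$ in (7). Since the factors use disjoint variables, there are at most $s$ other factors.

Let $g=\sum_Cg_Cx_C$ be one of these, and fix a monomial $x_{C_0}$ occurring in it. After the substitution, $g$ becomes
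$$t^{w(C_0\setminus S)}\sum_Cg_C\;t^{\,w(C\setminus S)-w(C_0\setminus S)}\,x_{C\cap S}.$$
If $g_C\neq0$, then $|C\triangle C_0|\le d$. So each exponent of $t$ inside the sum is a signed sum of at most $d$ weights $w_j$ with $j\notin S$.

Multiplying at most $s$ such factors, we can write the $i$-th summand of (7) as $R_iQ_i$. Here $R_i\in K$, and $Q_i$ is a polynomial in $(x_a)_{a\in S}$ all of whose coefficients lie in $K_\Lambda$.

*Step 3: count dimensions.* For $T\subseteq S$, compare the coefficients of $x_{S\setminus T}$ in (7). This gives
$$\alpha\,t^{w(T)}\in\sum_{i=1}^kR_iK_\Lambda.$$
Multiplying by $K_U$, we obtain
$$\alpha K_{U+w(T)}\subseteq\sum_{i=1}^kR_iK_{U+\Lambda}.$$
The right side does not depend on $T$. By Lemma 7(a), the left sides together span $\alpha K=K$. Taking dimensions over $K_0$ and using Lemma 7(b),
$$W\le k\,|U+\Lambda|\le ke^{-s/50}W<W,$$
a contradiction. ∎

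**Corollary 9.** Let $Z\subseteq\mathbb F$ have $nW+1$ elements. Then
$$\mathcal H_{k,d}=\bigl\{(\tau^{w_1},\dots,\tau^{w_n})+\mathbf 1_M\ :\ \tau\in Z,\ M\subseteq[n],\ |M|<2s\bigr\}$$
is an explicit hitting set for sums of at most $k$ $d$-products. Its size is $2^{O(m\log m)}$, where $m=O(d^2\log k\log n)$.

*Proof.* Let $f\in\mathbb F[x]$ be a nonzero such sum, and let $x_M$ be a monomial of least degree in $f(x+\gamma)$. Proposition 8 gives $|M|<2s$.

The value $f(\gamma+\mathbf 1_M)$ is the sum, over $T\subseteq M$, of the coefficients of $x_T$ in $f(x+\gamma)$. Only $T=M$ contributes. So this value is a nonzero polynomial in $t$. Its degree is at most $nW$, so it is nonzero at some $\tau\in Z$.

The set has at most $(nW+1)(n+1)^{2s}$ points. The size bound and explicitness follow from (4) and Lemma 6. ∎

**Proof of Theorem 1.** Apply Corollary 9 with $d=2$. Then $m=O(\log k\log n)$ and $\log m=O(\log\log(nk))$. ∎

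**Proof of Theorem 2.** Use the same weights, and note that $2s\le100\ln k+2$. Suppose the coefficient vectors of $D(x+\gamma)$ in degrees below $2s$ do not span all its coefficient vectors. Then some $c\in K^k$ is orthogonal to all the former but not to all the latter. The polynomial $\sum_ic_iP_i$ contradicts Proposition 8. ∎

## 6. Depth 4: proof of Theorem 3

Sparse factors can have large diameter. However, two monomials that agree on a random half of the variables are unlikely to be far apart. Taking a coefficient with respect to that half therefore makes all diameters small.

Put $d=\lceil2\log N\rceil+2$ and $\mathcal H_0=\mathcal H_{k,d}$. Corollary 9 gives
$$\log|\mathcal H_0|=O(\log^2N\cdot\log k\cdot\log n\cdot\log\log N).$$
For $A\subseteq[n]$, the projection $\mathcal H_0|_A$ is a hitting set for sums of $k$ $d$-products in the variables indexed by $A$.

Identify $[n]$ with a subset of the field with $2^{\lceil\log n\rceil}$ elements, and fix a nonzero $\mathbb F_2$-linear functional $\chi$ on that field. For each polynomial $\pi$ of degree less than $d$ over that field, let
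$$A_\pi=\{j\in[n]:\chi(\pi(j))=0\}.$$
There are at most $(2n)^d$ choices of $\pi$. For uniform $\pi$, the events $j\in A_\pi$ have probability $1/2$ and are $d$-wise independent.

Define $\mathcal H(X)\subseteq\mathbb F^X$ recursively for $X\subseteq[n]$. Let $\mathcal H(\varnothing)$ consist of the empty assignment. For $X\ne\varnothing$, let
$$\mathcal H(X)=\bigcup_{\pi:\ |X\cap A_\pi|\ge|X|/4}\ \mathcal H_0|_{X\cap A_\pi}\times\mathcal H(X\setminus A_\pi).$$
The recursion has depth $O(\log n)$. Hence $\mathcal H([n])$ is explicit and has size $\bigl((2n)^d|\mathcal H_0|\bigr)^{O(\log n)}$, which is the claimed bound.

We show by induction on $|X|$ that $\mathcal H(X)$ hits every nonzero $f$ in the class whose circuit uses only variables indexed by $X$. This is clear for $X=\varnothing$.

For $X\ne\varnothing$, choose $\pi$ uniformly, and put $A=X\cap A_\pi$ and $B=X\setminus A_\pi$. Consider two bad events.

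- We have $|B|>3|X|/4$. By Markov's inequality, this has probability at most $2/3$.
- Some factor $g_{ij}$ has monomials $x_C,x_{C'}$ with $|C\triangle C'|>d$ and $C\triangle C'\subseteq A$. This has probability at most $N^22^{-d}\le1/4$.

Since $2/3+1/4<1$, we can fix $\pi$ for which neither event occurs.

Choose $T\subseteq B$ such that $f_T=[x_T]_Bf$ is nonzero. By Lemma 5, $f_T$ is a sum of at most $k$ variable-disjoint products of coefficients of the $g_{ij}$. Two monomials of such a coefficient come from monomials $x_C,x_{C'}$ of $g_{ij}$ that agree on $B$. Thus $C\triangle C'\subseteq A$, and so $|C\triangle C'|\le d$.

It follows that $f_T$ is a sum of at most $k$ $d$-products. Hence $f_T(y)\ne0$ for some $y\in\mathcal H_0|_A$. Substituting $y$ into $f$ leaves a nonzero polynomial in the variables indexed by $B$. The substitution does not increase the top fan-in or the number of monomials. By induction, this polynomial is nonzero at some $y'\in\mathcal H(B)$. Then $(y,y')\in\mathcal H(X)$ and $f(y,y')\ne0$. ∎

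## 7. Beyond multilinearity: proof of Theorem 4

Without multilinearity, the cofactor $\alpha$ in (7) may depend on the variables indexed by $S$. We handle this with a multivariate version of the argument.

Let $s=\lfloor\log_{4/3}k\rfloor+1$, and apply Lemma 6 with $E=25rd$. Then $m=O(r^2d^2\log k\log n)$. Introduce variables $z_1,\dots,z_m$, and put
$$G_j(z)=\prod_{\ell\in I_j}z_\ell.$$
For $M\subseteq[n]$, let $f_M$ be obtained from $f$ by substituting $x_j=G_j(z)$ for every $j\notin M$.

**Proposition 10.** If $f\ne0$ is in the class of Theorem 4, then $f_M\ne0$ for some $M$ with $|M|<2s$.

*Proof.* Since $f_{[n]}=f$, there is an inclusion-minimal $M$ with $f_M\ne0$. Suppose $|M|\ge2s$, and take $S$ and the sets $B_a$ from Lemma 6.

Introduce variables $u=(u_a)_{a\in S}$. Let $\Phi$ be obtained from $f_M$ by replacing $z_\ell$ with $u_az_\ell$ for all $a\in S$ and $\ell\in B_a$. Regard $\Phi$ as a polynomial in $(x_a)_{a\in S}$ and $u$ over the field
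$$L_0=\mathbb F\bigl(z,(x_j)_{j\in M\setminus S}\bigr).$$
It has three properties.

1. $\Phi\ne0$, since setting every $u_a=1$ recovers $f_M$.
2. For each $a\in S$, $\Phi$ vanishes under the substitution $x_a=G_a(z)u_a^h$. Indeed, $f_{M\setminus\{a\}}=0$, and our replacement turns $G_a(z)$ into $G_a(z)u_a^h$.
3. $\Phi=\sum_{i=1}^kR_i(u)\,Q_i(x,u)$, where each $Q_i$ has total degree at most $hs/25$ in $u$.

For property 3, let $Q_i$ collect the factors of the $i$-th product that contain a variable indexed by $S$, and let $R_i$ collect the rest. There are at most $rs$ factors in $Q_i$, each of degree at most $d$ in the original variables. Each $G_j$ with $j\notin M$ acquires degree at most $h/E$ in $u$. So the degree of $Q_i$ in $u$ is at most $rsdh/E=hs/25$.

Let $\xi_{a,0},\xi_{a,1}$ $(a\in S)$ be $2s$ new indeterminates, and let $L$ be an algebraic closure of $L_0(\xi)$. For $\sigma\in\{0,1\}^S$, define a polynomial and an ideal in $L[u]$ by
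$$\Phi_\sigma(u)=\Phi\bigl((\xi_{a,1-\sigma_a})_{a\in S},\,u\bigr),\qquad J_\sigma=\bigl(G_a(z)u_a^h-\xi_{a,\sigma_a}:a\in S\bigr).$$
Let $V$ be the $L$-span of the polynomials
$$u^\nu\Phi_\sigma,\qquad\nu\in\{0,\dots,h-1\}^S,\quad\sigma\in\{0,1\}^S.\tag{8}$$

*Lower bound on $\dim V$.* If $\sigma'\ne\sigma$, then $1-\sigma'_a=\sigma_a$ for some $a$. Property 2 then gives $\Phi_{\sigma'}\in J_\sigma$.

Let $u^*\in L^S$ be any zero of $J_\sigma$. The $2s$ elements $\xi_{a,1-\sigma_a}$ and $u_a^*$ $(a\in S)$ generate a field over $L_0$ that contains all $2s$ indeterminates $\xi$. They are therefore algebraically independent over $L_0$. By property 1, $\Phi_\sigma(u^*)\ne0$. By the Nullstellensatz, $\Phi_\sigma$ is a unit modulo $J_\sigma$.

The monomials $u^\nu$ with $\nu\in\{0,\dots,h-1\}^S$ form a basis of $L[u]/J_\sigma$. So reducing a linear relation among the polynomials (8) modulo $J_\sigma$ shows that all its coefficients with index $\sigma$ vanish. This holds for every $\sigma$. Hence $\dim V=(2h)^s$.

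*Upper bound on $\dim V$.* For $\mu\in\mathbb Z_{\ge0}^S$, put $\operatorname{ex}(\mu)=\sum_a\max(0,\mu_a-h+1)$. By property 3, $V$ lies in the span of the polynomials $R_iu^\mu$ with $i\in[k]$ and $\operatorname{ex}(\mu)\le hs/25$. The number of such $\mu$ is at most
$$\sum_{\mu}\exp\Bigl(\frac4h\Bigl(\frac{hs}{25}-\operatorname{ex}(\mu)\Bigr)\Bigr)=e^{4s/25}\Bigl(h+\frac1{e^{4/h}-1}\Bigr)^s\le\Bigl(e^{4/25}\cdot\frac{5h}4\Bigr)^s\le\Bigl(\frac{3h}2\Bigr)^s.$$

Thus $(2h)^s\le k(3h/2)^s$, that is, $k\ge(4/3)^s$. This contradicts the choice of $s$. ∎

**Proof of Theorem 4.** Each product has at most $nr$ nonconstant factors, so $\deg f\le nrd$. The nonzero polynomial $f_M$ from Proposition 10 has fewer than $m+2s$ variables. Its individual degrees are at most $nrd$, because each $G_j$ is multilinear. It is therefore nonzero somewhere on any grid of side $nrd+1$.

For every $M$ with $|M|<2s$, map such a grid into $\mathbb F^n$ by keeping the coordinates $x_j$ for $j\in M$ and setting $x_j=G_j(z)$ for $j\notin M$. The union of the images is an explicit hitting set of size at most
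$$(n+1)^{2s}(nrd+1)^{m+2s}=(nrd)^{O(r^2d^2\log k\log n)}.\qquad∎$$

## 8. Limitations

Theorem 1 improves the bound of [AGKS13] whenever $\delta=\omega(\log\log(nk))$. For smaller distance, and for constant top fan-in, the earlier specialized bounds remain at least as good. We do not obtain hitting sets of polynomial size. The argument also does not cover multilinear circuits of depth five or more, or sums of polynomially many ROABPs in different orders.
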